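\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,algorithm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gap}{\mathrm{Gap}}

\title{A variable smoothing method with optimal adaptivity for submodular maximization over a down-closed polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds of parallel value queries are needed to maximize a nonnegative submodular function of $n$ elements over a matroid, or its multilinear extension over a down-closed polytope. As in the variable smoothing scheme of \cite{XPZ}, each iteration of our method takes \emph{one} step on a smoothed first-order model and then updates the smoothing parameter, which here is a \emph{vector}, by an explicit rule. For monotone objectives, we obtain the ratio $1-1/e-\epsilon$ in $O\big(\epsilon^{-2}+\frac{\log n}{\epsilon\log(2+\epsilon\log n)}\big)$ rounds. For fixed $\epsilon$ this is $O(\log n/\log\log n)$, which matches the lower bound of Balkanski and Singer. It improves the bounds $O(\log n)$ for a cardinality constraint and $O(\log n\log k)$ for a matroid of rank $k$. For nonmonotone objectives, we attain the ratio $0.401$ of the sequential algorithm of Buchbinder and Feldman, again in $O(\log n/\log\log n)$ rounds. The best ratio known to us in polylogarithmically many rounds was $1/e-\epsilon$.
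\end{abstract}

\section{Introduction}

Let $f$ be a real-valued function on the subsets of $[n]\coloneqq\{1,\ldots,n\}$, given through a value oracle. For $x\in[0,1]^n$, let $R(x)$ be the random set that contains each $j$ independently with probability $x_j$. Our subject is the problem
\begin{equation}\label{opt}
F_*\coloneqq\max_{x\in\cC}\ F(x),\qquad\text{where } F(x)\coloneqq\E f(R(x)),
\end{equation}
under the following standing assumption.

\begin{assumption}\label{ass}
\begin{enumerate}[{\rm (i)}]
\item The function $f$ is nonnegative and submodular, i.e., $f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$ for all $X,Y\subseteq[n]$.
\item The set $\cC\subseteq[0,1]^n$ is a polytope that contains the $n$ standard unit vectors. It is down-closed, i.e., $0\le y\le x\in\cC$ implies $y\in\cC$.
\end{enumerate}
\end{assumption}

\noindent The requirement on unit vectors is harmless for discrete problems, since an element that is infeasible on its own can be deleted. We call $f$ \emph{monotone} if $f(X)\le f(Y)$ whenever $X\subseteq Y$. Two standard instances of \eqref{opt} follow.

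\begin{example}[Matroids]\label{ex-matroid}
Let $\cC$ be the convex hull of the indicator vectors of the independent sets of a loopless matroid; a cardinality constraint is a special case. Then $F_*\ge f(I)$ for every independent set $I$. Conversely, randomized pipage rounding \cite{CCPV,Von} turns any $x\in\cC$, in polynomial time and without querying $f$, into a random independent set $I$ with $\E f(I)\ge F(x)$. Hence a guarantee for \eqref{opt} transfers without loss to the maximization of $f$ over the matroid.
\end{example}

\begin{example}[Packing constraints]\label{ex-packing}
For any $A\in[0,1]^{m\times n}$, the set $\cC=\{x\in[0,1]^n:Ax\le\one\}$ satisfies Assumption~\ref{ass}(ii). This covers the usual relaxations of knapsack and matching constraints.
\end{example}

The \emph{adaptivity} of an algorithm \cite{BS} is the number of rounds in which it queries $f$. A round consists of polynomially many queries, which may depend on the answers from earlier rounds only. Computations that do not involve $f$ are not counted. Balkanski and Singer \cite{BS} proved that a constant approximation ratio requires $\Omega(\log n/\log\log n)$ rounds, even for monotone $f$ and a cardinality constraint. For that case they obtained a constant ratio in $O(\log n)$ rounds.

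For monotone $f$, the best ratio attainable with polynomially many queries is $1-1/e$ \cite{NW,CCPV}. For fixed $\epsilon$, the ratio $1-1/e-\epsilon$ was reached in $O(\log n)$ rounds under a cardinality constraint \cite{BRS1,EN1,FMZ,CQ1}. For a matroid of rank $k$, it was reached in $O(\log n\log k)$ rounds \cite{BRS2} and in $O(\log^2n)$ rounds \cite{ENV,CQ2}. For Example~\ref{ex-packing}, the known bounds are polylogarithmic in both $n$ and $m$ \cite{CQ1,ENV}. The approach of Ene, Nguyen and Vladu \cite{ENV} is the closest to ours. Roughly speaking, it evaluates the gradient at a look-ahead point and relies on the inequality
\begin{equation}\label{lookahead}
F(x+d)\ge F(x)+\langle\nabla F((1+\epsilon)x),d\rangle\qquad\text{for }0\le d\le\epsilon x.
\end{equation}
With such steps a coordinate grows by a factor of at most $1+\epsilon$ per round, so it needs $\Omega(\log n)$ rounds to move from $1/n$ to a constant.

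For nonmonotone $f$, there is also a gap in the ratio. The ratio $1/e-\epsilon$ is attainable in $O(\log n)$ rounds under a cardinality constraint \cite{EN2} and in $O(\log^2n)$ rounds under a matroid constraint \cite{ENV}; see also \cite{CCK}. Sequential algorithms reach $0.385$ \cite{BF1} and $0.401$ \cite{BF2}, but they rely on local search procedures with polynomially many dependent steps. To the best of our knowledge, the following two questions have remained open. \emph{Is the lower bound $\Omega(\log n/\log\log n)$ attainable, for a cardinality constraint or even for all matroids? Can the ratio $1/e$ be exceeded for nonmonotone objectives in polylogarithmically many rounds?}

We answer both questions affirmatively, for every polytope in Assumption~\ref{ass}. A related scheme is the smoothing extended sequential quadratic method of Xu, Pong and Zhang \cite{XPZ} for constrained difference-of-convex optimization. Like other variable smoothing methods (see, e.g., \cite{BW,SMW}), it takes a single step for each value of the smoothing parameter. The stepsize is proportional to that parameter, and all parameters are then updated by explicit rules. In its analysis, a merit function absorbs the changes of the smoothing \cite[Lemma~3.1]{XPZ}. Moreover, an iteration that exposes an inadequate penalty parameter forces that parameter to move, so such iterations are few \cite[Theorem~3.1]{XPZ}. A counting argument then yields an iteration with both a short step and adequate parameters \cite[Theorem~3.2]{XPZ}.

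Our method has a similar structure. No penalty is needed, because $\cC$ can be kept in the subproblem, and the parameter that adapts is the smoothing parameter itself. It is a vector $\epsilon v^k$ with $v^k\in\cC$, and it takes the place of the shift $\epsilon x$ in \eqref{lookahead}. Given $K\ge2$, we maximize a smoothed model over the points of $\cC$ that lie, essentially, below $(K/\epsilon)v^k$. We take one step with the maximizer $y^k$ and set
\begin{equation}\label{v-update}
v^{k+1}=(1-\epsilon)v^k+\epsilon y^k.
\end{equation}
If the upper bound binds in coordinate $j$, then \eqref{v-update} multiplies $v^k_j$ by at least $K$. Hence each bound binds in only a small fraction of the iterations, and in the other iterations it can be ignored. The number of iterations is of order $K+\log n/\log K$ for fixed $\epsilon$, which we balance to get $O(\log n/\log\log n)$. This counting is akin to Clarkson's iterative reweighting \cite{Cla}, and the same balance appears in the distributed vertex cover algorithm of \cite{BCS}.

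The resulting ratios are $1-1/e-\epsilon$ for monotone $f$ (Corollary~\ref{cor-mono}) and $0.401$ in general (Corollary~\ref{cor-nonmono}). The constant $0.401$ and the inequalities that produce it are due to Buchbinder and Feldman \cite{BF2}. Our contribution there is the number of rounds.

Section~\ref{sec2} collects the facts on submodularity and smoothing that we use. Section~\ref{sec3} presents a smoothing local search method and bounds its complexity. Sections~\ref{sec4} and~\ref{sec5} treat the monotone and the nonmonotone settings.

\section{Notation and preliminaries}\label{sec2}

Inequalities between vectors, and the operations $\vee$ (maximum), $\wedge$ (minimum) and $[\cdot]_+$, are understood coordinatewise. The vector of all ones is $\one$. We write $x\odot y$ for the coordinatewise product and put
\[
x\oplus y\coloneqq x+(\one-x)\odot y=\one-(\one-x)\odot(\one-y).
\]
Scalar multiplication takes precedence over $\oplus$. The intersection and the union of independent sets $R(x)$ and $R(y)$ are distributed as $R(x\odot y)$ and $R(x\oplus y)$, respectively. For $S\subseteq[n]$, the vector $x_{-S}$ is obtained from $x$ by setting the coordinates in $S$ to zero. For $a\ge0$, we let
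\begin{equation}\label{Kdef}
\mathcal K(a)\coloneqq\min\{K\in\mathbb N:\ K\ge2,\ K\ln(1+K)\ge a\}=O\Big(1+\frac{a}{\ln(2+a)}\Big).
\end{equation}

\subsection{Optimality conditions}

We call $\Phi:[0,1]^n\to\R_+$ \emph{admissible} if it is affine in each coordinate and $\nabla\Phi(x)\ge\nabla\Phi(y)$ whenever $x\le y$. The function $F$ is admissible: we have $\partial_jF(x)=\E[f(R(x)\cup\{j\})-f(R(x)\setminus\{j\})]$, which is nonincreasing in $x$ by submodularity. Nonnegative combinations of admissible functions are admissible. So is $x\mapsto\Phi(a+b\odot x)$ when $\Phi$ is admissible, $a,b\ge0$ and $a+b\le\one$. The next lemma is standard.

\begin{lemma}\label{lm-basic}
Let $\Phi$ be admissible. The following hold whenever all arguments lie in $[0,1]^n$.
\begin{enumerate}[{\rm (i)}]
\item If $d\ge0$ or $d\le0$, then $t\mapsto\Phi(x+td)$ is concave.
\item If $x\le y$ and $d\ge0$, then $\Phi(y+d)-\Phi(y)\le\Phi(x+d)-\Phi(x)$.
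\item Let $x,y\in[0,1]^n$ and $t\in[0,1]$. Then $\Phi((1-t)x+ty)\ge(1-t)^2\Phi(x)$. If $y\le x$ or $y\ge x$, then $\Phi((1-t)x+ty)\ge(1-t)\Phi(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the derivative $\langle\nabla\Phi(x+td),d\rangle$ is nonincreasing in $t$. For (ii), integrate $\langle\nabla\Phi(y+td),d\rangle\le\langle\nabla\Phi(x+td),d\rangle$ over $[0,1]$. The second claim in (iii) follows from (i) and $\Phi(y)\ge0$. For the first claim, let $x'=(1-t)x+t(x\wedge y)$ and $y'=x'+[y-x]_+\in[0,1]^n$. Then $(1-t)x+ty=(1-t)x'+ty'$, and we apply the second claim twice.
\end{proof}

We will compare our iterates with a point $o\in\cC$ from which some coordinates have been deleted. The loss is bounded by weights that do not depend on the iterate.

\begin{lemma}[Deleting coordinates]\label{lm-weights}
Let $\Phi$ be admissible, $B\ge\max_{\cC}\Phi$ and $o\in\cC$. Then $\Phi(x\oplus o)\le2B$ for all $x\in\cC$. Moreover, there are $m_1,\ldots,m_n\ge0$ with $\sum_jm_j\le B$ such that
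\[
\Phi(x\oplus o)-\Phi(x\oplus o_{-S})\le m(S)\coloneqq\sum_{j\in S}m_j\qquad\forall x\in[0,1]^n,\ S\subseteq[n].
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lm-basic}(ii), $\Phi(x\oplus o)\le\Phi(x)+\Phi((\one-x)\odot o)-\Phi(0)$. This is at most $2B$ for $x\in\cC$, since $\cC$ is down-closed.

Write $w^{<j}\coloneqq w_{-\{j,\ldots,n\}}$ and set $m_j\coloneqq o_j[\partial_j\Phi(o^{<j})]_+$. Pass from $x\oplus o_{-S}$ to $x\oplus o$ by raising the coordinates in $S$ in increasing order. Just before coordinate $j$ is raised by $(1-x_j)o_j$, the current point is at least $o^{<j}$. Hence $\Phi$ increases by at most $m_j$, which gives the displayed inequality. Finally, let $J=\{j:m_j>0\}$ and $w=o_{-([n]\setminus J)}\in\cC$. Since $w^{<j}\le o^{<j}$,
\[
B\ge\Phi(w)-\Phi(0)=\sum_{j\in J}o_j\,\partial_j\Phi(w^{<j})\ge\sum_{j\in J}m_j.\qedhere
\]
\end{proof}

\begin{definition}[Local optimality gap]
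For an admissible $\Phi$ and $x,o\in[0,1]^n$, let
\[
\Gap_\Phi(x;o)\coloneqq\Phi(x\oplus o)+\Phi(x\odot o)-2\Phi(x).
\]
\end{definition}

By Lemma~\ref{lm-basic}(i), $\Gap_\Phi(x;o)\le\langle\nabla\Phi(x),o-x\rangle$. Thus the gap is nonpositive for all $o\in\cC$ when $x$ is a stationary point of $\Phi$ over $\cC$. Inequalities of this kind are what approximation algorithms use from fractional local search \cite{CVZ,BF1,BF2}.

\subsection{Smoothing approximation}

From now on, the parameters $\epsilon$, $K$ and $\eta$ of our algorithms satisfy
\begin{equation}\label{param}
1/\epsilon\in\{4,5,\ldots\},\qquad K\in\{2,3,\ldots\},\qquad\eta=\epsilon^2/K.
\end{equation}
Although $F$ is a polynomial, its gradient can vary on the scale $1/n$. For instance, $\partial_jF(t\one)=(1-t)^{n-1}$ when $f(X)=\min\{|X|,1\}$. We therefore replace the linearization at $x$ by a model built from the gradients at two shifted points.

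\begin{definition}[Smoothed model]\label{def-model}
Let $\Phi$ be admissible and $x,v\in[0,1]^n$. Put $p\coloneqq x\oplus\epsilon v$ and $q\coloneqq(1-\eta)x$. The model of $\Phi$ at $x$ with smoothing vector $v$ is the concave function
\[
M(y)\coloneqq\sum_{j=1}^n\min\big\{\partial_j\Phi(p)(y_j-x_j),\ \partial_j\Phi(q)(y_j-x_j)\big\}.
\]
\end{definition}

The two parts of the next proposition stand in for the two defining properties of a smoothing approximation in \cite[Definition~2.2]{XPZ}. The first permits steps proportional to the smoothing vector. The second describes the bias, which we will be able to control only on average along the iterates.

\begin{proposition}\label{prop-model}
In the setting of Definition~\ref{def-model}, the following hold.
\begin{enumerate}[{\rm (i)}]
\item If $y\in[0,1]^n$ and $y\le x\vee(K/\epsilon)v$, then $\Phi(x+\eta(y-x))\ge\Phi(x)+\eta M(y)$.
\item Let $o\in[0,1]^n$ and $S\subseteq[n]$. Let $w_j=x_jo_j$ for $j\in S$ and $w_j=o_j$ otherwise. Then
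\[
M(w)\ge(1-\epsilon)\Phi(x\oplus o_{-S})+\Phi(x\odot o)-\frac{\Phi(p)}{1-\epsilon}-\frac{\Phi(q)}{1-\eta}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(i) If $y_j>x_j$, then $\eta y_j\le\epsilon v_j$, and so $\eta(y_j-x_j)\le\eta y_j(1-x_j)\le p_j-x_j$. Hence every point $z$ on the segment from $x$ to $x+\eta(y-x)$ satisfies $q\le z\le p$. It follows that $\nabla\Phi(p)\le\nabla\Phi(z)\le\nabla\Phi(q)$, and thus $\langle\nabla\Phi(z),y-x\rangle\ge M(y)$. Integration along the segment proves (i).

(ii) We have $w-x=\alpha-\beta$, where $\alpha=(\one-x)\odot o_{-S}\ge0$ and $\beta=x\odot(\one-o)\ge0$. Therefore
\begin{align*}
M(w)&\overset{\rm(a)}\ge\langle\nabla\Phi(p),\alpha\rangle-\langle\nabla\Phi(q),\beta\rangle\\
&\overset{\rm(b)}\ge\frac{\Phi(p+(1-\epsilon)\alpha)-\Phi(p)}{1-\epsilon}+\frac{\Phi(q-(1-\eta)\beta)-\Phi(q)}{1-\eta},
\end{align*}
where (a) uses $\nabla\Phi(p)\le\nabla\Phi(q)$ and (b) uses Lemma~\ref{lm-basic}(i). The two new arguments are
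\[
p+(1-\epsilon)\alpha=(1-\epsilon)(x\oplus o_{-S})+\epsilon(x\oplus v)\quad\text{and}\quad q-(1-\eta)\beta=(1-\eta)(x\odot o),
\]
and both lie in $[0,1]^n$. By Lemma~\ref{lm-basic}(iii), the values of $\Phi$ at these points are at least $(1-\epsilon)^2\Phi(x\oplus o_{-S})$ and $(1-\eta)\Phi(x\odot o)$, respectively.
\end{proof}

Item (i) forces an upper bound on $y$ in our subproblems. The next lemma shows that only the binding coordinates of such a bound matter.

\begin{lemma}\label{lm-box}
Let $M$ be concave, $c\in\R^n_+$, and let $y$ maximize $M$ over $\{y'\in\cC:y'\le c\}$. If $w\in\cC$ satisfies $w_j\le c_j$ for every $j$ with $y_j=c_j$, then $M(y)\ge M(w)$.
\end{lemma}
\begin{proof}
For small $\theta>0$, the point $(1-\theta)y+\theta w$ is feasible. Hence $M(y)\ge(1-\theta)M(y)+\theta M(w)$.
\end{proof}

The following proposition is our counterpart of \cite[Theorem~3.1]{XPZ}. It holds regardless of how the points $y^k$ are chosen.

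\begin{proposition}[Each coordinate is rarely binding]\label{prop-count}
Let $T\in\mathbb N$ satisfy $\epsilon T\ln(1+K)\ge\ln n$. Let $y^0,\ldots,y^{T-1}\in[0,1]^n$, let $v^0=\one/n$, and define $v^1,\ldots,v^T$ by \eqref{v-update}. Put
\begin{equation}\label{Sk}
S_k\coloneqq\{j\in[n]:\ y^k_j\ge(K/\epsilon)v^k_j\}.
\end{equation}
Then each $j$ belongs to at most $3\epsilon T$ of the sets $S_0,\ldots,S_{T-1}$. In particular, the weights in Lemma~\ref{lm-weights} satisfy $\sum_{k<T}m(S_k)\le3\epsilon TB$.
\end{proposition}
\begin{proof}
We always have $v^{k+1}_j\ge(1-\epsilon)v^k_j$. If $j\in S_k$, then $v^{k+1}_j\ge(1-\epsilon+K)v^k_j\ge(1-\epsilon)(1+K)v^k_j$. Thus, if $j$ belongs to $N$ of the sets, then
\[
1\ge v^T_j\ge n^{-1}(1-\epsilon)^T(1+K)^N.
\]
Since $-\ln(1-\epsilon)\le2\epsilon$ and $\ln(1+K)\ge1$, we get $N\le(\ln n+2\epsilon T)/\ln(1+K)\le3\epsilon T$.
\end{proof}

We close this section with the evaluation of $F$. A \emph{$\delta$-oracle} for $\Phi$ returns, at a given $x$, a number within $\delta$ of $\Phi(x)$ and a vector within $\delta$ of $\nabla\Phi(x)$ in the $\ell_1$-norm. A \emph{batch} is a set of oracle calls made simultaneously.

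\begin{remark}[Implementing the oracle]\label{rm-oracle}
Under Assumption~\ref{ass}, we have $f(\emptyset)\le F_*$ and $f(\{j\})\le F_*$ for all $j$. By subadditivity, $0\le f\le nF_*$. Hoeffding's inequality shows that the mean of $N$ independent samples of $f(R(x))$ is within $\zeta F_*/(2n)$ of $F(x)$, except with probability $2\exp(-N\zeta^2/(2n^4))$. Each $\partial_jF(x)$ is a difference of two values of $F$. Hence a batch of polynomially many calls to a $\zeta F_*$-oracle for $F$ can be simulated in one round of $\mathrm{poly}(n,1/\zeta,\log(1/\rho))$ queries, with failure probability at most $\rho$. The value $F_*$ need not be known.

Consider the fictitious run in which every inaccurate answer is replaced by the exact one. It uses a true $\zeta F_*$-oracle, and it coincides with the actual run unless some batch fails. Thus, if the total failure probability is at most $\rho$, the expected value of an output in $\cC$ drops by at most $\rho F_*$.
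\end{remark}

\section{Smoothing local search}\label{sec3}

\subsection{Algorithm}

Algorithm~\ref{alg-ls} computes a point with a small local optimality gap.

\begin{algorithm}[ht]
\caption{Smoothing local search for an admissible $\Phi$ over $\cC$}\label{alg-ls}
\begin{description}
\item[Require.] $\epsilon$ as in \eqref{param}, and an oracle for $\Phi$. Let $K=\mathcal K(\epsilon^2\ln n)$, $\eta=\epsilon^2/K$, $T=K/\epsilon^3$, $x^0=0$, $v^0=\one/n$ and $k=0$.
\item[Step 1.] Query the gradients at $p^k=x^k\oplus\epsilon v^k$ and $q^k=(1-\eta)x^k$. Let $\widehat M_k$ be the model at $x^k$ in Definition~\ref{def-model}, formed with the returned vectors.
\item[Step 2.] Compute a maximizer $y^k$ of $\widehat M_k$ over $\{y\in\cC:\ y\le x^k\vee(K/\epsilon)v^k\}$.
\item[Step 3.] Query the values at $x^k+\eta(y^k-x^k)$, $(1-\epsilon)p^k$ and $q^k$. Let $x^{k+1}$ be the one of these three points with the largest returned value.
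\item[Step 4.] Define $v^{k+1}$ by \eqref{v-update} and increase $k$ by one. If $k<T$, go to Step 1. Otherwise, return $x^{\hat k}$ with $\hat k$ drawn uniformly from $\{0,\ldots,T-1\}$.
\end{description}
\end{algorithm}

The first candidate in Step~3 is the actual step. The other two control the bias of the model: if $\Phi$ is much larger at a shifted point than at $x^k$, then the algorithm moves to that point, after scaling it into $\cC$ if necessary. Thus a large bias is paid for by an increase of $\Phi$.

\begin{lemma}[Well-definedness of Algorithm~\ref{alg-ls}]\label{lm-well}
Under Assumption~\ref{ass}(ii), Step~2 always has a solution, and $x^k$, $v^k$ and the three candidates in Step~3 belong to $\cC$.
\end{lemma}
\begin{proof}
We have $x^0\in\cC$, and $v^0\in\cC$ is the average of the unit vectors. Suppose that $x^k,v^k\in\cC$. The feasible set in Step~2 is compact and contains $0$, so $y^k$ exists. The points $v^{k+1}$ and $x^k+\eta(y^k-x^k)$ are in $\cC$ by convexity. Finally, $q^k\le x^k$ and $(1-\epsilon)p^k\le(1-\epsilon)x^k+\epsilon v^k$, and $\cC$ is down-closed.
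\end{proof}

\subsection{Complexity analysis}

\begin{theorem}[Complexity of local search]\label{th-ls}
Suppose that Assumption~\ref{ass}(ii) holds. Let $\Phi$ be admissible, let $B\ge\max_\cC\Phi$, and run Algorithm~\ref{alg-ls} with an $\epsilon\eta B$-oracle. Then
\[
\frac1T\sum_{k=0}^{T-1}\Gap_\Phi(x^k;o)\le17\epsilon B\qquad\forall o\in\cC.
\]
The number of batches is $2T=O\big(\epsilon^{-3}+\frac{\log n}{\epsilon\log(2+\epsilon^2\log n)}\big)$.
\end{theorem}
\begin{proof}
The number of batches follows from \eqref{Kdef}. Fix $o\in\cC$, let $m$ be as in Lemma~\ref{lm-weights}, and define $S_k$ by \eqref{Sk}. Let $M_k$ be the exact model at $x^k$ with smoothing vector $v^k$. Then $|M_k-\widehat M_k|\le2\epsilon\eta B$ on $[0,1]^n$. Let $V_k$ be the largest value of $\Phi$ at the three candidates in Step~3. By Lemma~\ref{lm-well}, Lemma~\ref{lm-basic}(iii) and the choice of $x^{k+1}$,
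\begin{equation}\label{Vk}
V_k\le B,\qquad\Phi(q^k)\le V_k,\qquad(1-\epsilon)\Phi(p^k)\le V_k,\qquad V_k\le\Phi(x^{k+1})+2\epsilon\eta B.
\end{equation}

Let $w^k$ be the point in Proposition~\ref{prop-model}(ii) for $x=x^k$ and $S=S_k$. Then $w^k\le o$, so $w^k\in\cC$. If the upper bound in Step~2 binds at $y^k_j$, then $j\in S_k$ and hence $w^k_j\le x^k_j$. Lemma~\ref{lm-box} therefore gives $\widehat M_k(w^k)\le\widehat M_k(y^k)$. Together with Proposition~\ref{prop-model}(i) and $4\eta\le1$, this yields
\begin{equation}\label{M-upper}
M_k(w^k)\le M_k(y^k)+4\epsilon\eta B\le\eta^{-1}\big(V_k-\Phi(x^k)\big)+\epsilon B.
\end{equation}
In the other direction,
\begin{align}
M_k(w^k)&\overset{\rm(a)}\ge(1-\epsilon)\Phi(x^k\oplus o_{-S_k})+\Phi(x^k\odot o)-\frac{V_k}{(1-\epsilon)^2}-\frac{V_k}{1-\eta}\notag\\
&\overset{\rm(b)}\ge\Phi(x^k\oplus o)-m(S_k)-2\epsilon B+\Phi(x^k\odot o)-2V_k-5\epsilon B.\label{M-lower}
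\end{align}
Here (a) follows from Proposition~\ref{prop-model}(ii) and \eqref{Vk}. In (b) we used Lemma~\ref{lm-weights}, the bound $V_k\le B$, and the inequalities $(1-\epsilon)^{-2}\le1+4\epsilon$ and $(1-\eta)^{-1}\le1+\epsilon$, which hold under \eqref{param}.

From \eqref{M-upper} and \eqref{M-lower}, we get
\begin{equation}\label{gap-k}
\Gap_\Phi(x^k;o)\le(\eta^{-1}+2)\big(V_k-\Phi(x^k)\big)+m(S_k)+8\epsilon B.
\end{equation}
We now average over $k$. The last relation in \eqref{Vk} and $1/T=\epsilon\eta$ give
\[
\frac1T\sum_{k<T}\big(V_k-\Phi(x^k)\big)\le\frac{\Phi(x^T)-\Phi(x^0)}T+2\epsilon\eta B\le3\epsilon\eta B.
\]
As $\eta^{-1}+2\le2\eta^{-1}$, the first term in \eqref{gap-k} contributes at most $6\epsilon B$. Moreover, $\epsilon T\ln(1+K)=\epsilon^{-2}K\ln(1+K)\ge\ln n$. By Proposition~\ref{prop-count}, the second term contributes at most $3\epsilon B$. The total is $17\epsilon B$.
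\end{proof}

\section{Monotone setting}\label{sec4}

In this section $f$ is monotone, so that $\nabla F\ge0$. No downward moves are needed, and the smoothing can be inserted directly into the continuous greedy method \cite{CCPV}. We use the measured form of that method \cite{FNS}; see Algorithm~\ref{alg-cg}.

\begin{algorithm}[ht]
\caption{Smoothing continuous greedy method for \eqref{opt} with monotone $f$}\label{alg-cg}
\begin{description}
\item[Require.] $\epsilon$ as in \eqref{param}, and an oracle for $F$. Let $K=\mathcal K(\epsilon\ln n)$, $\eta=\epsilon^2/K$, $T=1/\eta$, $x^0=0$, $v^0=\one/n$ and $k=0$.
\item[Step 1.] Query the gradient at $p^k=x^k\oplus\epsilon v^k$. Multiply the answer coordinatewise by $\one-x^k$ to get $\hat g^k$.
\item[Step 2.] Compute a maximizer $y^k$ of $\langle\hat g^k,y\rangle$ over $\{y\in\cC:\ y\le(K/\epsilon)v^k\}$.
\item[Step 3.] Let $x^{k+1}=x^k\oplus\eta y^k$, define $v^{k+1}$ by \eqref{v-update}, and increase $k$ by one. If $k<T$, go to Step 1. Otherwise, return $x^T$.
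\end{description}
\end{algorithm}

The iterates are nondecreasing. They belong to $\cC$, because $x^k\le\frac1T\sum_{i<T}y^i$. We first show that the changes of the smoothing vector are paid for by the increase of the objective.

\begin{lemma}[Total bias]\label{lm-bias}
Suppose that Assumption~\ref{ass} holds and that $f$ is monotone. Then the iterates of Algorithm~\ref{alg-cg} satisfy $\eta\sum_{k<T}\big(F(p^k)-F(x^k)\big)\le2\epsilon F_*$.
\end{lemma}
\begin{proof}
Let $d^k=(\one-x^k)\odot\nabla F(x^k)$ and $E_k=\langle d^k,v^k\rangle$. Then $0\le d^{k+1}\le d^k$. By Lemma~\ref{lm-basic}(i), we have $F(p^k)-F(x^k)\le\epsilon E_k$ and
\[
F(x^{k+1})-F(x^k)\ge\eta\langle(\one-x^k)\odot\nabla F(x^{k+1}),y^k\rangle\ge\eta\langle d^{k+1},y^k\rangle.
\]
In view of \eqref{v-update}, it follows that
\[
E_{k+1}=(1-\epsilon)\langle d^{k+1},v^k\rangle+\epsilon\langle d^{k+1},y^k\rangle\le(1-\epsilon)E_k+\frac\epsilon\eta\big(F(x^{k+1})-F(x^k)\big).
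\]
We sum over $k$ and use $E_T\ge0$ and $E_0=\frac1n\sum_j(f(\{j\})-f(\emptyset))\le F_*$. This gives $\epsilon\sum_{k<T}E_k\le(1+\epsilon/\eta)F_*$. It remains to multiply by $\eta$ and use $\eta\le\epsilon$.
\end{proof}

\begin{theorem}[Complexity in the monotone setting]\label{th-mono}
Suppose that Assumption~\ref{ass} holds and that $f$ is monotone. With an $\epsilon F_*$-oracle, Algorithm~\ref{alg-cg} returns $x^T\in\cC$ with
\[
F(x^T)\ge(1-1/e-6\epsilon)F_*.
\]
The number of oracle calls is $T=O\big(\epsilon^{-2}+\frac{\log n}{\epsilon\log(2+\epsilon\log n)}\big)$.
\end{theorem}
\begin{proof}
The bound on $T$ follows from \eqref{Kdef}. Let $o$ solve \eqref{opt}, let $m$ be as in Lemma~\ref{lm-weights} with $\Phi=F$ and $B=F_*$, and define $S_k$ by \eqref{Sk}. Put $g^k=(\one-x^k)\odot\nabla F(p^k)$. Then
\begin{align*}
\frac{F(x^{k+1})-F(x^k)}\eta&\overset{\rm(a)}\ge\langle g^k,y^k\rangle\overset{\rm(b)}\ge\langle g^k,o_{-S_k}\rangle-\epsilon F_*\\
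&\overset{\rm(c)}\ge F(p^k\oplus o_{-S_k})-F(p^k)-\epsilon F_*\overset{\rm(d)}\ge F_*-m(S_k)-F(p^k)-\epsilon F_*.
\end{align*}
Here (a) holds because $\eta y^k\le\epsilon v^k$, so that $x^k\le x^{k+1}\le p^k$. Inequality (b) follows from Lemma~\ref{lm-box} and $\|g^k-\hat g^k\|_1\le\epsilon F_*$. For (c), we use $g^k\ge(\one-p^k)\odot\nabla F(p^k)$ and Lemma~\ref{lm-basic}(i). For (d), we use Lemma~\ref{lm-weights} and $F(p^k\oplus o)\ge F(o)$.

With $\Delta_k\coloneqq F_*-F(x^k)$, the last display becomes
\[
\Delta_{k+1}\le(1-\eta)\Delta_k+\eta\big[F(p^k)-F(x^k)+m(S_k)+\epsilon F_*\big],
\]
and the bracket is nonnegative. Proposition~\ref{prop-count} applies, since $\epsilon T\ln(1+K)=\epsilon^{-1}K\ln(1+K)\ge\ln n$. Using it together with Lemma~\ref{lm-bias} and $\eta T=1$, we obtain
\[
\Delta_T\le(1-\eta)^T\Delta_0+2\epsilon F_*+3\epsilon F_*+\epsilon F_*\le(1/e+6\epsilon)F_*.\qedhere
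\]
\end{proof}

The lower bound that we match can be stated as follows.

\begin{proposition}[Balkanski and Singer \cite{BS}]\label{prop-lb}
There is a constant $c>0$ with the following property. Consider any randomized algorithm for maximizing a monotone submodular function under a cardinality constraint that makes polynomially many queries in at most $c\log n/\log\log n$ rounds. Its worst-case expected approximation ratio tends to zero as $n\to\infty$.
\end{proposition}

\begin{corollary}[Optimal adaptivity for monotone objectives]\label{cor-mono}
Suppose that Assumption~\ref{ass} holds, that $f$ is monotone, and let $\varepsilon\in(0,1-1/e)$. There is a randomized algorithm that makes $\mathrm{poly}(n,1/\varepsilon)$ queries in
\[
O\Big(\frac1{\varepsilon^2}+\frac{\log n}{\varepsilon\log(2+\varepsilon\log n)}\Big)
\]
rounds and returns $x\in\cC$ with $\E F(x)\ge(1-1/e-\varepsilon)F_*$. Consequently, for every fixed $\varepsilon$, the number of rounds needed for the expected ratio $1-1/e-\varepsilon$ is $\Theta(\log n/\log\log n)$, both for cardinality constraints and for general matroid constraints.
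\end{corollary}
\begin{proof}
Apply Theorem~\ref{th-mono} with $\epsilon=1/\lceil7/\varepsilon\rceil$, and Remark~\ref{rm-oracle} with total failure probability $\epsilon$. The last claim follows from Example~\ref{ex-matroid} and Proposition~\ref{prop-lb}.
\end{proof}

\section{Nonmonotone setting}\label{sec5}

We now drop monotonicity and follow the scheme of Buchbinder and Feldman \cite{BF2}. Given a guide $z\in\cC$, it maximizes $F$ approximately over the box $[0,z]$, and it runs a continuous greedy method that initially avoids $z$. The directions of this run then serve as new guides. In \cite{BF2}, each direction is a local maximizer of $F$ among the sufficiently good ascent directions. We instead add a multiple of $F$ to the objective of each greedy step. In this form, Theorem~\ref{th-ls} is all that is needed from local search.

We begin with the box. The next lemma concerns the double greedy method \cite{BFNS}. It combines the parallel versions in \cite{CFK,ENV2} with the unbalanced analysis used in \cite{MF,BF2}. We include a proof because we need both features together.

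\begin{lemma}[Maximization over a box]\label{lm-dg}
Let $H$ be admissible with $H\le B$ on $[0,1]^n$. Let $r\ge1$, let $L\ge4$ be an integer, and put $\tau=1/L$. With $L^2$ batches of two calls to a $\tau B$-oracle, one can compute $w\in[0,1]^n$ such that
\[
H(w)\ge\frac{2rH(o)+r^2H(\one)}{(1+r)^2}-8\tau B\qquad\forall o\in[0,1]^n.
\]
\end{lemma}
\begin{proof}
For $\theta\in[0,1]$ and $g,h\in\R$, let
\[
\chi(\theta;g,h)\coloneqq\theta g+r^2(1-\theta)h-2r\max\{(1-\theta)g,\theta h\}.
\]
If $g+h\ge0$, then $\max_\theta\chi\ge0$. Indeed, take $\theta=1$ if $h\le0$ and $\theta=0$ if $g\le0$. Otherwise, $\theta=g/(g+h)$ gives $\chi=(g-rh)^2/(g+h)$. Also, $\chi$ is $(1+r)^2$-Lipschitz in $(g,h)$ for the $\ell_1$-norm.

Let $N=L^2$, $\sigma=(1-2\tau)/N$, $\underline w^0=\tau\one$ and $\overline w^0=(1-\tau)\one$. Write $g^k=\nabla H(\underline w^k)$ and $h^k=-\nabla H(\overline w^k)$. For $k<N$, choose $\theta^k_j$ to maximize $\chi$ at the oracle's estimates of $(g^k_j,h^k_j)$, and set
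\[
\underline w^{k+1}=\underline w^k+\sigma\theta^k,\qquad\overline w^{k+1}=\overline w^k-\sigma(\one-\theta^k).
\]
Then $\overline w^k-\underline w^k=(N-k)\sigma\one$, and we return $w=\underline w^N=\overline w^N$. The vectors $g^k$ and $h^k$ are nonincreasing in $k$, and $g^k+h^k\ge0$. The properties of $\chi$ give
\begin{equation}\label{chi}
\textstyle\sum_j\chi(\theta^k_j;g^k_j,h^k_j)\ge-4(1+r)^2\tau B.
\end{equation}

Let $o^k=\underline w^k+(N-k)\sigma o$. The segment from $o^k$ to $o^{k+1}$ lies between $\underline w^k$ and $\overline w^k$, so $-h^k\le\nabla H\le g^k$ on it. Moreover, $o^{k+1}_j-o^k_j=\sigma[(1-o_j)\theta^k_j-o_j(1-\theta^k_j)]$. Hence
\[
H(o^{k+1})-H(o^k)\ge-\sigma\textstyle\sum_j\max\{(1-\theta^k_j)g^k_j,\ \theta^k_jh^k_j\}.
\]
By Lemma~\ref{lm-basic}(i), we also have
\[
H(\underline w^{k+1})-H(\underline w^k)\ge\sigma\langle g^{k+1},\theta^k\rangle,\qquad H(\overline w^{k+1})-H(\overline w^k)\ge\sigma\langle h^{k+1},\one-\theta^k\rangle.
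\]
Put $W_k=H(\underline w^k)+r^2H(\overline w^k)+2rH(o^k)$ and $D_k=\langle g^k+h^k,\one\rangle\ge0$. The last three inequalities and \eqref{chi} give
\begin{equation}\label{W}
W_{k+1}-W_k\ge-4\sigma(1+r)^2\tau B-\sigma r^2(D_k-D_{k+1}).
\end{equation}
Lemma~\ref{lm-basic}(i) gives $\tau D_0\le H(\underline w^0)-H(0)+H(\overline w^0)-H(\one)\le2B$. Since $o^0=(1-2\tau)o+2\tau(\one/2)$, Lemma~\ref{lm-basic}(iii) gives $W_0\ge r^2H(\one)+2rH(o)-(r^2+8r)\tau B$. Summing \eqref{W} and using $N\sigma\le1$ and $\sigma\le\tau^2$, we get
\[
(1+r)^2H(w)=W_N\ge r^2H(\one)+2rH(o)-\big(3r^2+8r+4(1+r)^2\big)\tau B.
\]
The claim follows because $3r^2+8r\le4(1+r)^2$.
\end{proof}

We next fix the constants. Let $t=0.368$ and $r=2.21$, and define
\begin{gather*}
c_1=(2-t)e^t-1,\qquad c_2=e^t-1,\qquad c_3=(2-t)e^t-2,\qquad c_4=\tfrac12(1-t)^2,\\
\nu=\frac{c_2r}{r+4},\qquad\beta=\frac{2c_2(1+r)^2}{r(r+4)}.
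\end{gather*}
From $1.444842<e^t<1.444843$, we get $c_1>1.357982$, $c_3<0.357984$, $\nu>0.158309$ and $\beta<0.66798$. Since $c_4=0.199712$ and $e<2.718282$, it follows that
\begin{equation}\label{numerics}
c_3\le c_4+\nu\qquad\text{and}\qquad\frac{c_1}{e+\beta}>0.40102.
\end{equation}
Let $L$ be a positive multiple of $125$, and put $\tau=1/L$ and $s=tL\in\mathbb N$. Define a probability vector $\pi$ on $[L]$ and weights $\lambda_i\in[0,1]$ by
\[
\pi_i=0\ \ (i\le s),\qquad\pi_i=\frac{2(L-i+1)}{(L-s)(L-s+1)}\ \ (i>s),\qquad\lambda_i=\frac{\nu\pi_i}{(1+\tau)^{i-1}}.
\]

\begin{algorithm}[ht]
\caption{Guided smoothing method for \eqref{opt}}\label{alg-main}
\begin{description}
\item[Require.] $L$ as above, and an oracle for $F$. Let $z=0$. Perform Steps 1--3 (one \emph{stage}) $L$ times.
\item[Step 1.] Apply Lemma~\ref{lm-dg} to $H=F(z\odot\cdot)$ to get $w$. Record $\hat z=z\odot w$.
\item[Step 2.] Let $y^0=0$. For $i=1,\ldots,L$, let $u^i=\one-z$ if $i\le s$ and $u^i=\one$ otherwise, and put
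\[
H_i(x)=F\big(y^{i-1}+(u^i-y^{i-1})\odot x\big),\qquad\Phi_i(x)=H_i(\tau x)+\lambda_iF(x).
\]
Let $d^i$ be the output of Algorithm~\ref{alg-ls} for $\Phi_i$ with $\epsilon=\tau^2$, and set
\[
y^i=y^{i-1}+\tau(u^i-y^{i-1})\odot d^i.
\]
After the last $i$, record $y^L$.
\item[Step 3.] Draw $J\in[L]$ according to $\pi$. The guide of the next stage is $z'=d^J$.
\item[Output.] Query the values of the $2L$ recorded points and return the best one.
\end{description}
\end{algorithm}

By induction, $0\le y^{i-1}\le u^i$, so $H_i$ and $\Phi_i$ are admissible. For $x\in\cC$, the argument of $F$ in $H_i(\tau x)$ is at most $\tau(d^1+\cdots+d^{i-1}+x)$ and hence lies in $\cC$. Thus $y^i\in\cC$ and $\max_\cC\Phi_i\le2F_*$. Also, $\hat z\in\cC$, and $H\le F_*$ in Step~1.

For the rest of this section, $o$ is a fixed solution of \eqref{opt}. Within a stage with guide $z$, we write
\[
a\coloneqq F(z\oplus o)\le2F_*,\qquad b\coloneqq F(z\odot o)\le F_*,\qquad\Gamma_i\coloneqq H_i(\tau d^i\oplus o).
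\]
The next lemma converts a small local optimality gap into the progress of a greedy step.

\begin{lemma}\label{lm-step}
Let $H$ be admissible, $\tau\in(0,\frac12]$ and $G(x)=H(\tau x)$. Then, for all $x\in[0,1]^n$,
\[
\Gap_G(x;o)\ge\tau H(\tau x\oplus o)-(1+\tau)H(\tau x)+(1-\tau^2)H(0).
\]
\end{lemma}
\begin{proof}
Let $c=\tau x+(\one-x)\odot o\in[0,1]^n$. Lemma~\ref{lm-basic}(i) gives $G(x\oplus o)\ge(1-\tau)G(x)+\tau H(c)$. Since $\tau x\oplus o=c+(1-\tau)\,x\odot o$ and $\tau\le1-\tau$, Lemma~\ref{lm-basic}(ii) and (i) give
\[
H(\tau x\oplus o)-H(c)\le H((1-\tau)\,x\odot o)-H(0)\le\frac{1-\tau}\tau\big(G(x\odot o)-H(0)\big).
\]
Eliminating $H(c)$, we obtain
\[
G(x\oplus o)+G(x\odot o)\ge(1-\tau)G(x)+\tau H(\tau x\oplus o)+\tau G(x\odot o)+(1-\tau)H(0).
\]
Now use $G(x\odot o)\ge(1-\tau)H(0)$, from Lemma~\ref{lm-basic}(iii), and subtract $2G(x)$.
\end{proof}

The following bounds are those of \cite{BF2}, written for our iterates.

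\begin{lemma}\label{lm-Gamma}
Let $\kappa=1-\tau$. In every stage of Algorithm~\ref{alg-main},
\begin{align*}
\Gamma_i&\ge F_*-b-(1-\kappa^i)a&&\text{if }i\le s,\\
\Gamma_i&\ge\kappa^{i-s}\big(F_*-(1-\kappa^s)a\big)+\tau\kappa^{i-1}\sum_{j=s+1}^iF(d^j\oplus o)&&\text{if }i>s.
\end{align*}
\end{lemma}
\begin{proof}
For any sets $X$, $O$ and $Z$, submodularity and nonnegativity give
\begin{gather*}
f(O\setminus Z)+f(O\cap Z)\ge f(O),\qquad f((X\cup O)\setminus Z)+f(Z\cup O)\ge f(O\setminus Z),\\
f((X\setminus Z)\cup O)+f(Z\cup O)\ge f(O).
\end{gather*}
Take independent $X=R(x)$, $O=R(o)$ and $Z=R(z)$, and write $\bar z=\one-z$. For every $x\in[0,1]^n$, we get
\begin{equation}\label{three}
F(\bar z\odot o)\ge F_*-b,\qquad F(\bar z\odot(x\oplus o))\ge F_*-b-a,\qquad F((\bar z\odot x)\oplus o)\ge F_*-a.
\end{equation}
Unfolding Step~2 shows that $\Gamma_i=\gamma_i(\tau,\ldots,\tau)$, where, for $\xi\in[0,1]^i$,
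\[
\gamma_i(\xi)\coloneqq\begin{cases}
F\big(\bar z\odot(\xi_1d^1\oplus\cdots\oplus\xi_id^i\oplus o)\big)&\text{if }i\le s,\\[2pt]
F\big([\bar z\odot(\xi_1d^1\oplus\cdots\oplus\xi_sd^s)]\oplus\xi_{s+1}d^{s+1}\oplus\cdots\oplus\xi_id^i\oplus o\big)&\text{if }i>s.
\end{cases}
\]
The argument of $F$ is affine and nondecreasing in each $\xi_j$, so $\gamma_i$ is concave in each $\xi_j$ by Lemma~\ref{lm-basic}(i). Hence $\Gamma_i\ge\E\gamma_i(\xi)$, where the $d^j$ are held fixed and the $\xi_j$ are independent Bernoulli variables with mean $\tau$.

Let $i\le s$. By \eqref{three}, $\gamma_i(0)\ge F_*-b$, and $\gamma_i(\xi)\ge F_*-b-a$ for all $\xi$. As $\xi=0$ with probability $\kappa^i$, the first bound follows.

Let $i>s$. The event $\xi_{s+1}=\cdots=\xi_i=0$ has probability $\kappa^{i-s}$. On it, $\gamma_i(\xi)\ge F_*-a$ by \eqref{three}, and $\gamma_i(\xi)=F_*$ if also $\xi_1=\cdots=\xi_s=0$. For each $j\in\{s+1,\ldots,i\}$, the event that $\xi$ is the $j$th unit vector has probability $\tau\kappa^{i-1}$, and on it $\gamma_i(\xi)=F(d^j\oplus o)$. These events are disjoint and $\gamma_i\ge0$, which gives the second bound.
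\end{proof}

\begin{theorem}[Complexity in the nonmonotone setting]\label{th-nonmono}
Suppose that Assumption~\ref{ass} holds. Let $K=\mathcal K(\tau^4\ln n)$, and run Algorithm~\ref{alg-main} with a $(\tau^6/K)F_*$-oracle for $F$. Then it uses $O(L^8K)$ batches, and its output $x\in\cC$ satisfies
\[
\E F(x)\ge(0.40102-C/L)F_*,
\]
where $C$ is an absolute constant.
\end{theorem}
\begin{proof}
There are $L^2$ calls to Algorithm~\ref{alg-ls}, with $2KL^6$ batches each, and $L^3+1$ other batches. Below, $O(\tau)$ denotes a quantity bounded in absolute value by an absolute constant times $\tau$. We first consider one stage, and take expectations conditionally on everything before its Step~2.

The oracle for $F$ yields an oracle for $\Phi_i$ with the accuracy required in Theorem~\ref{th-ls} for $\epsilon=\tau^2$ and $B=2F_*$. Hence $\E\,\Gap_{\Phi_i}(d^i;o)\le34\tau^2F_*$. The gap is linear in the function, and we have $H_i(0)=F(y^{i-1})\le F_*$ and $H_i(\tau d^i)=F(y^i)$. Lemma~\ref{lm-step} therefore gives
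\[
\E\big[(1+\tau)F(y^i)-F(y^{i-1})\big]\ge\E\big[\tau\Gamma_i+\lambda_i\Gap_F(d^i;o)\big]-35\tau^2F_*.
\]
Multiply by $(1+\tau)^{i-1}$ and sum over $i$. Since $(1+\tau)^L\le e$ and $F\ge0$,
\begin{equation}\label{sum}
e\,\E F(y^L)\ge\E\sum_{i=1}^L\tau(1+\tau)^{i-1}\Gamma_i+\nu\,\E\,\Gap_F(z';o)-O(\tau)F_*.
\end{equation}

We insert the bounds of Lemma~\ref{lm-Gamma}. Uniformly in $i\le L$, we have $(1+\tau)^{i-1}=e^{i\tau}+O(\tau)$ and $\kappa^i=e^{-i\tau}+O(\tau)$. Up to $O(\tau)F_*$, the terms that do not involve the $d^j$ thus add up to
\[
\int_0^t\big[e^\theta(F_*-b)-(e^\theta-1)a\big]\,d\theta+(1-t)\big[e^tF_*-(e^t-1)a\big]=c_1F_*-c_2b-c_3a.
\]
For $j>s$, the coefficient of $F(d^j\oplus o)\in[0,2F_*]$ is
\[
\tau^2\sum_{i=j}^L(1-\tau^2)^{i-1}\ge(1-\tau)\tau^2(L-j+1)\ge(1-\tau)c_4\pi_j,
\]
where the last inequality uses $L-s=(1-t)/\tau$. Define
\[
\Theta(x)\coloneqq c_4F(x\oplus o)+\nu\,\Gap_F(x;o).
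\]
Then \eqref{sum} becomes
\begin{equation}\label{greedy}
e\,\E F(y^L)\ge c_1F_*-c_2b-c_3a+\E\,\Theta(z')-O(\tau)F_*.
\end{equation}

In Step~1, we have $H(o)=b$ and $H(\one)=F(z)=\frac12(a+b-\Gap_F(z;o))$. Lemma~\ref{lm-dg} and the definitions of $\beta$ and $\nu$ give
\begin{equation}\label{boxbound}
\beta F(\hat z)\ge c_2b+\nu a-\nu\,\Gap_F(z;o)-O(\tau)F_*.
\end{equation}
We add \eqref{greedy} and \eqref{boxbound}. Since $a\ge0$ and $c_3-\nu\le c_4$ by \eqref{numerics}, we obtain
\[
\E\big[eF(y^L)+\beta F(\hat z)\big]\ge c_1F_*+\E\,\Theta(z')-\Theta(z)-O(\tau)F_*.
\]

Now take total expectations and average over the $L$ stages. The terms with $\Theta$ telescope, and $|\Theta|\le(2c_4+3\nu)F_*$ on $\cC$ by Lemma~\ref{lm-weights}. Hence the largest value $V$ of $F$ at a recorded point satisfies $(e+\beta)\E V\ge(c_1-O(\tau))F_*$. The final selection loses at most $2\tau F_*$, and \eqref{numerics} gives the claim.
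\end{proof}

\begin{corollary}[Optimal adaptivity for nonmonotone objectives]\label{cor-nonmono}
Under Assumption~\ref{ass}, there is a randomized algorithm that makes $\mathrm{poly}(n)$ queries in $O(\log n/\log\log n)$ rounds and returns $x\in\cC$ with $\E F(x)\ge0.401F_*$. For a matroid, it yields an independent set whose expected value is at least $0.401$ times the optimum. The number of rounds is optimal up to a constant factor.
\end{corollary}
\begin{proof}
Fix $L$ with $C/L\le10^{-5}$ in Theorem~\ref{th-nonmono}. Then $K=O(\log n/\log\log n)$ by \eqref{Kdef}. Apply Remark~\ref{rm-oracle} with total failure probability $10^{-5}$. The remaining claims follow from Example~\ref{ex-matroid} and Proposition~\ref{prop-lb}.
\end{proof}

\begin{remark}[Scope of the results]
\begin{enumerate}[{\rm (i)}]
\item Our bounds count rounds of queries to $f$. Step~2 of Algorithms~\ref{alg-ls} and~\ref{alg-cg} can be written as a linear program over the intersection of $\cC$ with a box. It is solvable in polynomial time when $\cC$ has a polynomial-time separation oracle, and by sorting for a cardinality constraint. We do not bound its parallel time for a general $\cC$.
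\item Optimality refers to the dependence of the number of rounds on $n$. We do not claim that the dependence on $\varepsilon$ in Corollary~\ref{cor-mono}, or the ratio in Corollary~\ref{cor-nonmono}, is best possible; see \cite{LLV} for lower bounds in terms of $\varepsilon$. The constant hidden in Corollary~\ref{cor-nonmono} is very large, and we have not tried to reduce it or the number of queries.
\end{enumerate}
\end{remark}

\end{document}
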